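\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\sH}{{\mathscr H}}
\newcommand{\CH}{{\mathsf H}}
\newcommand{\CM}{{\mathsf M}}
\newcommand{\CS}{{\mathsf S}}
\newcommand{\hG}{\hat G}
\newcommand{\hB}{\hat B}
\newcommand{\hT}{\hat T}
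\newcommand{\tG}{\tilde G}
\newcommand{\tT}{\tilde T}
\newcommand{\tY}{\tilde Y}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\St}{{\rm St}}
\newcommand{\car}{\stackrel{\simeq}{\longrightarrow}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The Kazhdan--Lusztig isomorphism in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize the pro-$p$ Iwahori--Hecke algebra of any split reductive $p$-adic group, with coefficients in $\overline{\bbF}_p$, as an equivariant $K$-theory of a Steinberg variety of the dual group. The underlying monoidal category is defined by a weight condition coming from the Vinberg monoid. We obtain a faithful spherical module in which every simple Hecke module occurs. For simply connected groups, we show that the Iwahori part of the category is monoidally equivalent to the derived category of Iwahori-equivariant $\overline{\bbF}_p$-sheaves on the affine flag variety in characteristic $p$.
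\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a non-archimedean local field $F$ with residue field $\bbF_q$ of characteristic $p$ and a split connected reductive group $G$ over $F$. Put $k=\overline{\bbF}_p$. The pro-$p$ Iwahori--Hecke algebra $\sH^{(1)}_k$ of $G(F)$ and its direct factor $\sH_k$, the Iwahori--Hecke algebra, are basic tools in the mod $p$ Langlands program \cite{V1}, \cite{V3}. With complex coefficients, the passage from Hecke modules to Langlands parameters rests on the theorem of Kazhdan--Lusztig and Ginzburg \cite{KL}, \cite{CG}, which identifies the affine Hecke algebra with the equivariant $K$-theory of the Steinberg variety of the dual group $\hG$. In that theorem the parameter $q$ is the class of a character of $\Gm$. It is a unit and cannot be specialized to $0$. Schmidt \cite{S1} began the geometric study of the case $q=0$ by finding the regular representation of $\sH_k$ in the $K'$-theory of the affine flag variety $\cF$ of $G$. The dual group does not enter his description.

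\vskip8pt

We prove a Kazhdan--Lusztig isomorphism at $q=0$ for the whole algebra $\sH^{(1)}_k$, for every $G$ and every $p$. We then relate it to the affine flag variety by an equivalence of categories.

\vskip8pt

Here is a more precise account. Let $Y$ be the variety of pairs $(\tau,\xi)$, where $\tau:\bbF_q^\times\to\hG$ is a homomorphism and $\xi$ is an element of the Lie algebra fixed by $\tau$. Let $\tY\to Y$ parametrize in addition a Borel subgroup containing the pair, and put $\St=\tY\times_Y\tY$. The derived category $\CH$ of $\hG\times\Gm$-equivariant coherent sheaves on $\St$ acts by convolution on the corresponding category $\CM$ for $\tY$. We call an object of $\CM$ \emph{effective} if, at each torus fixed point, the weights of the cocharacter $(2\rho,1)$ on its fibre are bounded below by a certain explicit integer. For trivial $\tau$ this says that the torus action on the fibres extends to the closure of the torus in the Vinberg monoid of $\hG$. Let $\CM^+\subset\CM$ be the category of effective objects and let $\CH^+\subset\CH$ be the category of kernels which preserve it. Writing $v$ for the twist by the standard character of $\Gm$, we form the quotients
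$$\CH_0=\CH^+/v\CH^+\qquad{\rm and}\qquad \CM_0=\CM^+/v\CM^+.$$
These definitions make no reference to Hecke algebras. Our main result (Theorem \ref{main}) identifies $K_0(\CH^+)$ with the generic pro-$p$ Iwahori--Hecke algebra over the polynomial ring $\bbZ[v]$, and it gives an isomorphism of algebras
$$\sH^{(1)}_k\car K_0(\CH_0)\otimes k.$$
The resulting \emph{spherical module} $K_0(\CM_0)\otimes k$ is faithful. The Jordan--H\"older factors of its fibre at a central character are all the simple modules with that central character, the supersingular case included (Corollary \ref{spherical}).

\vskip8pt

Suppose now that $G$ is semisimple and simply connected, and let $\CH_0^{\rm un}$ be the factor of $\CH_0$ on which $\tau$ is trivial. Let $\Shv(\cF)$ be the abelian category of Iwahori-equivariant constructible \'etale $k$-sheaves on the affine flag variety over $k$. We construct a monoidal equivalence (Theorem \ref{duality})
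$$\CH_0^{\rm un}\car D^b\Shv(\cF).$$
It is a counterpart at $q=0$ of Bezrukavnikov's equivalence \cite{Be}. On Grothendieck groups it matches the Demazure operators of $\hG$ with those of \cite{S1}. It also yields a Satake equivalence, under which the simple representations of $\hG$, extended minimally to the Vinberg monoid, become the constant sheaves on the Schubert varieties of the affine Grassmannian (Corollary \ref{satake}).

\vskip8pt

We do not construct Galois representations, and we prove the equivalence only for trivial $\tau$. Note also that $D^b\Shv(\cF)$ is the derived category of an abelian category. It does not see the Artin--Schreier cohomology of the cells or of their stabilizers.

\vskip8pt

We finish by comparing with earlier work. The Vinberg monoid entered the subject with Zhu's integral Satake isomorphism \cite{Z}. P\'epin and Schmidt proposed to base a generic and mod $p$ Kazhdan--Lusztig theory on it, and they constructed the spherical module for ${\rm GL}_2$ \cite{PS}. For general $G$, Schmidt \cite{S2} described the commutative Bernstein subalgebra and the centre of $\sH_k^{(1)}$ in dual terms, and he recorded that a spherical module was lacking already for ${\rm GL}_n$. On the side of $G$, Cass, van den Hove and Scholbach \cite{CHS} obtained the generic Iwahori--Hecke algebra from anti-effective motives on $\cF$. Mod $p$ sheaves on $\cF$ and on the affine Grassmannian were studied by Cass \cite{C1}, \cite{C2}. A mod $p$ version of Bezrukavnikov's equivalence is put forward as a goal in \cite[\S1.1]{C2}, and a link between such sheaves and the Vinberg monoid is asked for in the introduction of \cite{Z}.

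Several of our tools are adapted from other settings. For trivial $\tau$, the kernels of \S\ref{dem} and the braid group action are essentially those of Bezrukavnikov--Riche \cite{BR}. We reprove what we need, in order to allow all $\tau$ and all $p$. Our estimates of local cohomology follow the method of Teleman \cite{Te} and Halpern-Leistner \cite{HL}, and similar weight conditions define the stable bases of the Springer resolution \cite{SZZ}. The objects $\cE_w$ below lift the integral Bernstein basis of Vign\'eras \cite{V2}. They are coherent analogues of the Wakimoto sheaves of \cite{AB}.

\section{The dual group and its Steinberg varieties}\label{setup}

Let $T\subset G$ be a split maximal torus and $\Lambda=X_*(T)$. Let $R\subset\Lambda$ be the set of coroots and $R^+$ a positive system. For $\beta\in R$ we write $\beta^\vee$ for the corresponding root and $\sgn(\beta)=\pm1$ for its sign. Put $2\rho=\sum_{\beta\in R^+}\beta^\vee$. Let $W_0$ be the finite Weyl group and $W=\Lambda\rtimes W_0$, with sets of simple reflections $S_0\subset S$. For $s\in S$, let $\alpha_s\in R^+$ be the element whose reflection is the image of $s$ in $W_0$. For $u\in W_0$ put $R(u)=\{\beta\in R^+: u^{-1}\beta<0\}$. The length of $w=t_\lambda u\in W$ is \cite{IM}
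\begin{equation}\label{length}
\ell(w)=\sum_{\beta\in R^+}|m_\beta(w)|,\qquad
m_\beta(w)=\begin{cases}\langle\lambda,\beta^\vee\rangle-1&\text{if }\beta\in R(u),\\ \langle\lambda,\beta^\vee\rangle&\text{otherwise.}\end{cases}
\end{equation}
If $a$ lies in the fundamental alcove, then $m_\beta(w)=\lfloor\langle wa,\beta^\vee\rangle\rfloor$.

\vskip8pt

Let $\hG\supset\hT$ be the dual group over $k$. Its weight lattice is $\Lambda$ and its set of roots is $R$. Let $\hB$ be the Borel subgroup with roots $-R^+$ and let $\cB=\hG/\hB$. We denote by $\fg\supset\fb\supset\ft$ the Lie algebras of the corresponding groups in the simply connected cover of the derived group of $\hG$. Put $\tG=\hG\times\Gm$ and $\tT=\hT\times\Gm$. Let $v$ be the standard character of $\Gm$, and let $\Gm$ act on $\fg$ through $v^{-2}$. The characters of $\tT$ are written $v^ne^\lambda$.

We use two real valued homomorphisms on $X^*(\tT)$. The first is
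$$\nu(v^ne^\lambda)=n+\langle\lambda,2\rho\rangle.$$
For the second, choose an injective homomorphism $h:\Lambda\to{\mathbb R}$ which is positive on $R^+$, and put $h(v^ne^\lambda)=h(\lambda)$.

The pull-back of the Vinberg monoid of $\hG$ along $2\rho$ has unit group $\tG$. The characters of its diagonal submonoid $V_{\hT}$ are the $v^ne^\lambda$ with $n\geq\ell(t_\lambda)$, cf. \cite[\S\S1.2--1.3]{Z}. These are the characters on whose $W_0$-orbit $\nu$ is non-negative. They span a finitely generated ring $A$. Nothing else about the monoid will be used.

\vskip8pt

Put $\Gamma=\bbF_q^\times$, a cyclic group of order prime to $p$. The finite set $\bbT^\vee=\Hom(\Gamma,\hT(k))$ is the set of $k$-valued characters of $\bbT=T(\bbF_q)=\Lambda\otimes\Gamma$. For $\chi\in\bbT^\vee$ let
$$R_\chi=\{\beta\in R:\beta\circ\chi=1\},\qquad R_\chi^+=R_\chi\cap R^+.$$
The reflections in the elements of $R_\chi$ fix $\chi$. Let $\fg_\chi$, $\fb_\chi$ and $B_\chi=\hT\ltimes U_\chi$ be the fixed points of $\chi(\Gamma)$ in $\fg$, $\fb$ and $\hB$. We consider the smooth $\tG$-varieties
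\begin{align*}
Y&=\{(\tau,\xi):\ \tau\in\Hom(\Gamma,\hG),\ \xi\in\fg^{\tau(\Gamma)}\},\\
\tY&=\{(\tau,\xi,B')\in Y\times\cB:\ \tau(\Gamma)\subset B',\ \xi\in\fb'\},
\end{align*}
where $\fb'\subset\fg$ is the Borel subalgebra belonging to $B'$. The projection $\pi:\tY\to Y$ is proper. The connected components of $\tY$ are the $\tY_\chi=\hG\times^{B_\chi}\fb_\chi$ for $\chi\in\bbT^\vee$. Its $\tT$-fixed points are the $(\chi,0,x\hB)$ with $x\in W_0$. We denote such a point by $(\chi,x)$, or by $x$ when $\chi$ is understood. It lies on $\tY_{x^{-1}\chi}$. The \emph{Steinberg variety} is
$$\St=\tY\times_Y\tY=\coprod_{\chi}\hG\times^{B_\chi}Z_\chi.$$
Here $X_\chi\subset\tY$ denotes the smooth subvariety $\{\tau=\chi\}$, and $i:Z_\chi\hookrightarrow X_\chi$ is the zero scheme of the map $X_\chi\to\fg_\chi/\fb_\chi$ given by $\xi$.

Fix $\chi$. The part of $Z_\chi$ above the Bruhat cell of $x\in W_0$ is
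$$Z_x=B_\chi\times^{B_\chi\cap{}^x\hB}(\fb_\chi\cap{}^x\fb).$$
As $\hT$-modules, $T_xX_\chi\simeq\fg_\chi$ and $T_xZ_x\simeq\fb_\chi$. In particular $Z_\chi$ has the expected dimension. So $i$ is a regular embedding and $\St$ agrees with the derived fibre product. The normal space $N_x$ of $Z_x$ in $X_\chi$ at $x$ has the $\hT$-weights $R^+_\chi$. The cotangent space $T_x^*Z_x$ is the sum of a space with $\hT$-weights $R_\chi^+$ and of $\ft^*$, on which $\tT$ acts by $v^2$.

\vskip8pt

From now on, functors, fibres and fibre products are derived, and derived categories carry their usual enhancements. \emph{Generated} means generated under shifts and cones. Put
$$\CM=D^b\Coh^{\tG}(\tY),\qquad \CH=D^b\Coh^{\tG}(\St).$$
Since $\tY$ is smooth and $\pi$ is proper, the convolution
$$\cK*\cK'=p_{13*}(p_{12}^*\cK\otimes p_{23}^*\cK')$$
makes $\CH$ a monoidal category, cf. \cite[\S\S4--5]{BR}. It acts on $\CM$ by $\cK*\cM=p_{1*}(\cK\otimes p_2^*\cM)$. By base change it also acts on $D^b\Coh^{\tT}(X_\chi)$.

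Let $\cO(\lambda)$ be the line bundle on $\tY$ with fibre $e^{x\lambda}$ at $(\chi,x)$. We view line bundles on $\tY$ as objects of $\CH$ supported on the diagonal. The unit is $\one=\bigoplus_\chi\one_\chi$, where $\one_\chi=\cO_{\tY_\chi}$. For $\eta=v^ne^\lambda$ we abbreviate $v^n\cO(\lambda)*\cK$ to $\eta\cK$. Restriction to $Z_\chi$ identifies $\one_\chi*\CH$ with $D^b\Coh^{B_\chi\times\Gm}(Z_\chi)$, and $\eta\cK$ becomes the twist of $\cK$ by the character $\eta$.

\vskip8pt

We shall often use the graded Nakayama lemma in the following form.
\begin{itemize}
\item[(N)] Let an affine algebraic group act linearly on $V$, and suppose that a central $\Gm$ acts with positive weights. Then any bounded equivariant coherent complex on $V$ is a successive extension of shifts of the $L\otimes\cO_V$, where $L$ runs through the composition factors of the cohomology of its fibre at $0$.
\end{itemize}
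For a complex $C$ of $\tT$-modules, let $|C|$ be the character of its total cohomology and let $[C]$ be its Euler characteristic. The \emph{weights} of $C$ are those occurring in $|C|$. Inequalities between characters are meant coefficientwise.

\begin{lemma}\label{local}
Let $X$ be a smooth $\tT$-variety. Let $Z\subset X$ have a finite filtration by closed stable subsets with smooth strata $Z_x$. Suppose that $Z_x$ is closed in a stable open subset $X_x\subset X$, and that $X_x$ is a representation of $\tT$ with origin $x\in Z_x$ whose weights lie in an open half space. Let $N_x$ be the normal space of $Z_x$ at $x$. If $\cE\in D^b\Coh^{\tT}(X)$ is supported on $Z$, then
$$|R\Gamma(X,\cE)|\leq\sum_x|\cE_x\otimes\det N_x\otimes\Sym(N_x\oplus T_x^*Z_x)|.$$
\end{lemma}
\begin{proof}
The complex $R\Gamma(X,\cE)$ is a successive extension of the local cohomology complexes $R\Gamma_{Z_x}(X_x,\cE)$. By (N) it suffices to treat $R\Gamma_{Z_x}(X_x,\cO)$. This is concentrated in one degree. The filtration by order of pole shows that its character is that of $\det N_x\otimes\Sym(N_x\oplus T_x^*Z_x)$.
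\end{proof}

The lemma applies to $X=Z=\cB$ with its Bruhat cells, $X_x$ being the $x$-translate of the big cell through the base point. It applies to $Z_\chi\subset X_\chi$, using the preimages of these open sets.

\section{Equivariant $K$-theory}

\subsection{Demazure operators}\label{dem}

Let $s\in S_0$ and $\alpha=\alpha_s$. Replacing Borel subgroups by minimal parabolic subgroups of type $s$ in the definition of $\tY$ gives a smooth variety $\tY_s$ and a map $\pi_s:\tY\to\tY_s$. The Borel subgroups contained in such a parabolic subgroup form an \emph{$s$-line} in $\cB$. We define three objects $C_s,\Delta_s,\nabla_s$ of $\CH$, one component $\tY_\chi$ at a time.

Suppose that $\alpha\notin R_\chi$ and let $(\tau,\xi,B')\in\tY_\chi$. Then $\tau(\Gamma)$ has exactly two fixed points on the $s$-line through $B'$, and $\xi$ lies in both Borel subalgebras. Exchanging them is an isomorphism $\tY_\chi\simeq\tY_{s\chi}$. Here we let $C_s=\Delta_s=\nabla_s$ be the structure sheaf of its graph, twisted by $v$.

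Suppose that $\alpha\in R_\chi$. Then $\tau(\Gamma)$ fixes the $s$-line pointwise. So $\tY_\chi$ lies in a $\bP^1$-bundle over a component of $\tY_s$. It is the zero scheme of the section $\xi\bmod\fb'$ of $v^{-2}\cO(\alpha)$, and $\cO(\alpha)$ is the relative tangent bundle. Hence $\tY_\chi\times_{\tY_s}\tY_\chi$ is a divisor of relative degree two in a $\bP^1$-bundle over $\tY_\chi$. Write it as $D+D'$, where $D$ is the diagonal. Here we put
$$C_s=\cO_{D+D'},\qquad \Delta_s=\cO_{D'}(-D),\qquad\nabla_s=\cO_{D'}.$$
Thus $C_s$ is the kernel of the Demazure operator $\pi_s^*\pi_{s*}$, and $\Delta_s$ is the kernel of the fibre of the counit $\pi_s^*\pi_{s*}\to{\rm id}$.

For any $s\in S$ put $e_s=\bigoplus_{\chi:\,\alpha_s\in R_\chi}\one_\chi$.

\begin{lemma}\label{rankone}
Let $s\in S_0$. There are exact triangles and isomorphisms
\begin{equation}\label{triangles}
\begin{gathered}
\Delta_s\to C_s\to e_s,\qquad v^2e_s\to C_s\to\nabla_s,\\
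\nabla_s*\Delta_s\simeq v^2\one\simeq\Delta_s*\nabla_s.
\end{gathered}
\end{equation}
If $\langle\lambda,\alpha^\vee\rangle=0$, then $\nabla_s$ commutes with $\cO(\lambda)$. If $\langle\lambda,\alpha^\vee\rangle=1$, then $\nabla_s*\cO(s\lambda)*\nabla_s\simeq v^2\cO(\lambda)$.
\end{lemma}
\begin{proof}
Where $\alpha\notin R_\chi$, the exchange is an involution which takes $\cO(\lambda)$ to $\cO(s\lambda)$, and all assertions follow. Let $\alpha\in R_\chi$. The first triangle is clear. On $D$ we have $\cO(D+D')=v^{-2}\cO(\alpha)$ and $\cO(D)=\cO(\alpha)$. So $\cO_D(-D')=v^2\cO_D$, which gives the second triangle.

Since $D'$ has relative degree one, $p_{1*}\cO_{D'}=\cO$. Therefore
\begin{equation}\label{push}
(1\times\pi_s)_*\nabla_s=(1\times\pi_s)_*\one.
\end{equation}
Pulling back gives $\nabla_s*C_s\simeq C_s$, and the counit $\nabla_s*C_s\to\nabla_s$ becomes the restriction map. Its fibre $\nabla_s*\Delta_s$ is therefore $v^2\one$. The sheaf $\Delta_s$ is the ideal of $D$ in $C_s$, and $\nabla_s$ is the quotient of $C_s$ by its annihilator. So both are symmetric in the two factors, and $\Delta_s*\nabla_s\simeq v^2\one$ as well.

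If $\langle\lambda,\alpha^\vee\rangle=0$, then $\cO(\lambda)$ is pulled back from $\tY_s$. If $\langle\lambda,\alpha^\vee\rangle=1$, there is a sequence $0\to\cO(s\lambda)\to\cV\to\cO(\lambda)\to0$ with $\cV$ pulled back from $\tY_s$. On the $\bP^1$-bundle, the composite $p_1^*\cO(s\lambda)\to\cV\to p_2^*\cO(\lambda)$ has divisor $D$. So $\Delta_s\simeq\cO(s\lambda)*\nabla_s*\cO(-\lambda)$, and the last assertion follows from (\ref{triangles}).
\end{proof}

Let $f:X^*(\tT)\to{\mathbb R}$ be a homomorphism. We write $f_x(\cE)$ for the minimum of $f$ on the weights of the fibre $\cE_x$, with value $\infty$ if $\cE_x=0$.

\begin{lemma}\label{weights}
Let $\cE\in D^b\Coh^{\tT}(X_\chi)$, $x\in W_0$ and $\beta=x\alpha$. If $\beta\notin R_\chi$, then $(\Delta_s*\cE)_x=v\cE_{xs}$. If $\beta\in R_\chi$, then
$$[(\Delta_s*\cE)_x]=\frac{v^2-1}{1-e^\beta}[\cE_x]+\frac{1-v^2e^\beta}{1-e^\beta}[\cE_{xs}].$$
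If in the latter case $|f(e^\beta)|\geq2f(v)\geq0$, then
$$f_x(\Delta_s*\cE)\geq\begin{cases}\min\big(f_x(\cE),\,f_{xs}(\cE)\big)&\text{if }f(e^\beta)>0,\\
\min\big(f_x(\cE)+|f(e^\beta)|,\,f_{xs}(\cE)+2f(v)\big)&\text{if }f(e^\beta)<0.\end{cases}$$
\end{lemma}
\begin{proof}
The first case holds by definition. Let $\beta\in R_\chi$, and let $\bP$ be the $s$-line through $x$ and $xs$ in the zero section. Its tangent weight at $x$ is $e^\beta$. The derived fibre of $\pi_s$ through $x$ is $\bP$ with the Koszul complex $\cO\oplus v^2\Omega^1[1]$. This gives a triangle
$$v^2R\Gamma(\bP,\cE\otimes\Omega^1)[1]\to(\Delta_s*\cE)_x\to R\Gamma(\bP,\cE\otimes\cO(-x)),$$
and the fixed point formula computes the Euler characteristic. Put
$$P=(1+v^2)|\cE_x|+(1+v^2e^\beta)|\cE_{xs}|.$$
We apply Lemma \ref{local} to $\bP$, first with closed stratum $\{x\}$ and then with closed stratum $\{xs\}$. It bounds $|(\Delta_s*\cE)_x|$ by $P\sum_{j\geq0}e^{j\beta}$ and by $P\sum_{j\geq1}e^{-j\beta}$ respectively. These bounds give the two inequalities.
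\end{proof}

\subsection{Standard classes}

For a reduced expression $u=s_1\cdots s_n$ in $W_0$ put $\Delta_u=\Delta_{s_1}*\cdots*\Delta_{s_n}$. For now it may depend on the expression.

Fix $\chi$ and put $h_\chi=\sum_{\beta\in R^+_\chi}h(\beta)$. For $\cK\in\one_\chi*\CH$, we write $\cK_x$ for the fibre at $x$ of the complex $i_*\cK$ on the smooth variety $X_\chi$. We call $\cK$ \emph{balanced} if $h$ takes values in $[-h_\chi,0]$ on the weights of every $\cK_x$. Since $\Delta_s$ is symmetric, $i_*(\cK*\Delta_s)=\Delta_s*i_*\cK$.

\begin{lemma}\label{support}
Let $\cK=\one_\chi*\Delta_u$.
\begin{itemize}
\item[(a)] The object $\cK$ is supported on $\bigcup_{x\leq u}Z_x$. Away from $\bigcup_{x<u}Z_x$ it equals $v^r\cO_{Z_u}$, where $r=\#(R(u)\setminus R_\chi)$.
\item[(b)] The object $\cK$ is balanced. For $x\neq u$, the function $h$ is negative on the weights of $\cK_x$.
\end{itemize}
\end{lemma}
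\begin{proof}
For $u=1$ we have $\cK=\cO_{Z_1}$ and $|\cK_1|=|\bigwedge N_1^*|$. Assume both assertions for $u$, and let $us>u$, so that $u\alpha>0$.

(a) Convolution with $\Delta_s$ enlarges supports only along $s$-lines, which proves the first claim. If $u\alpha\notin R_\chi$, the exchange maps $Z_u$ onto $Z_{us}$, and $r$ increases by one. Let $u\alpha\in R_\chi$. Near $Z_{us}$ the object $\cK$ vanishes, so we must compute $\pi_s^*\pi_{s*}\cK$. The $s$-lines through points of $Z_{us}$ do not meet the cells $x<u$. We may therefore replace $\cK$ by $v^r\cO_{Z_u}$. The map $\pi_s$ embeds $Z_u$. The preimage of $\pi_s(Z_u)$ is the zero scheme of $\xi\bmod\fb'$ on a $\bP^1$-bundle over $Z_u$. The complement of the section $Z_u$ in this bundle is a vector bundle over the $B_\chi$-orbit of $us$, with fibre $\fb_\chi\cap{}^u\fb$. On this fibre, $\xi\bmod\fb'$ is a non-zero linear form with kernel $\fb_\chi\cap{}^{us}\fb$. So it cuts out $Z_{us}$ transversally.

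(b) Lemma \ref{weights} with $f=\pm h$ shows that $\cK*\Delta_s$ is balanced. Now take $f=-h$ and $x\neq us$. Then $f_{xs}(\cK)>0$. Also $f_x(\cK)>0$ unless $x=u$. For $x=u$ we have $f(e^{u\alpha})<0$, so the lemma adds $|f(e^{u\alpha})|>0$ to this term. In all cases $f_x(\cK*\Delta_s)>0$.
\end{proof}

We write $\Hom^\bullet$ for the sum of the groups of morphisms of all degrees.

\begin{lemma}\label{hombound}
Let $\cK,\cK'\in\one_\chi*\CH$ be balanced and let $h(\eta)\leq0$. Then $\dim\Hom^\bullet(\eta\cK,\cK')$ is at most the coefficient of $\eta$ in
$$\sum_{x\in W_0}|\cK_x^\vee\otimes\cK'_x\otimes\det N_x\otimes\Sym\ft^*|.$$
In particular, it is zero if $h(\eta)<0$.
\end{lemma}
\begin{proof}
The weights of $\cK_x^\vee$ and of $\cK'_x\otimes\det N_x$ satisfy $h\geq0$. Those of $N_x\oplus T^*_xZ_x$ satisfy $h>0$, except on $\ft^*$. Apply Lemma \ref{local} to $(i_*\cK)^\vee\otimes i_*\cK'$. It shows that the weights of the non-equivariant group $\Ext^\bullet_{X_\chi}(i_*\cK,i_*\cK')$ satisfy $h\geq0$, and that its part with $h=0$ is bounded by the displayed sum.

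Let $E^j=\Ext^j_{Z_\chi}(\cK,\cK')$, again non-equivariantly. It vanishes for $j\ll0$. Since $i$ is regular, the fibre of $i^*i_*\cK\to\cK$ is a successive extension of the $\cK\otimes\bigwedge^a(\fg_\chi/\fb_\chi)^*[a]$ with $a\geq1$. So the weights of the kernel of $E^j\to\Ext^j_{X_\chi}(i_*\cK,i_*\cK')$ occur in the spaces $E^{j-1-a}\otimes\bigwedge^a(\fg_\chi/\fb_\chi)$ with $a\geq1$. By induction on $j$, the weights of this kernel satisfy $h>0$, and those of $E^j$ satisfy $h\geq0$. Thus $E^\bullet$ obeys the same bounds as before.

Finally, $\Hom^\bullet(\eta\cK,\cK')$ is the $\eta$-weight space in the $U_\chi$-cohomology of $R\Hom_{Z_\chi}(\cK,\cK')$. The weights of the augmentation ideal of $k[U_\chi]$ satisfy $h>0$. Hence only the degree zero term of the normalized cochain complex contributes.
\end{proof}

Recall that a \emph{full exceptional collection} is a totally ordered generating family whose members have $\Hom^\bullet(\cE,\cE)=k$, with no morphisms of any degree from a later member to an earlier one. The members give a basis of the Grothendieck group. Each object $\cK$ is a successive extension of objects $\cE_j\otimes V_j$, with distinct members $\cE_j$ and non-zero graded vector spaces $V_j$. We call the $\cE_j$ the \emph{constituents} of $\cK$. One has $\Hom^\bullet(\cE_j,\cK)\neq0$ for the last constituent and $\Hom^\bullet(\cK,\cE_j)\neq0$ for the first.

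\begin{prop}\label{exceptional}
Up to isomorphism, $\Delta_u$ depends only on $u$. For fixed $\chi$, the objects $\eta\one_\chi*\Delta_u$ with $\eta\in X^*(\tT)$ and $u\in W_0$ form a full exceptional collection in $\one_\chi*\CH$. More precisely, if
$$\Hom^\bullet(v^ne^\lambda\one_\chi*\Delta_u,\ v^{n'}e^{\lambda'}\one_\chi*\Delta_{u'})\neq0,$$
then $(-h(\lambda),u,-n)\leq(-h(\lambda'),u',-n')$ lexicographically, for the Bruhat order on the middle entry.
\end{prop}
\begin{proof}
Apply Lemma \ref{hombound} to $\cK=\one_\chi*\Delta_u$ and $\cK'=\one_\chi*\Delta_{u'}$, formed with any reduced expressions. It gives $h(\lambda)\geq h(\lambda')$. Suppose equality holds, that is, $\lambda=\lambda'$. By Lemma \ref{support}(b) only $x=u$ contributes, so $u\leq u'$ by Lemma \ref{support}(a). If $u=u'$, then $|\cK_u|=|\cK'_u|=v^r|\bigwedge N_u^*|$, and the part of the bound with $h=0$ is $|\Sym\ft^*|$. Hence $n\geq n'$, and the dimension is at most one if $n=n'$. Fixing reduced expressions and refining the Bruhat order to a total order, we get an exceptional collection.

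For fullness, let $Z'$ be the union of the strata indexed by a Bruhat ideal, let $u$ be maximal in this ideal, and put $Z''=Z'\setminus Z_u$. By induction, the collection generates all objects supported on $Z''$. The quotient of $\one_\chi*\CH$ by these objects is the equivariant derived category of $Z_\chi\setminus Z''$. There, an object supported on $Z_u$ is a successive extension of shifts of coherent sheaves on the reduced stratum. By (N), applied to $\fb_\chi\cap{}^u\fb$, these are generated by the $\eta\cO_{Z_u}$. By Lemma \ref{support}(a) the collection therefore generates all objects supported on $Z'$.

Finally, let $\cK'$ come from another reduced expression of $u$. The first paragraph shows that its last constituent is at most $\one_\chi*\Delta_u$ and that its first is at least $\one_\chi*\Delta_u$. So $\cK'\simeq(\one_\chi*\Delta_u)\otimes V$, and $V=k$ by Lemma \ref{support}(a).
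\end{proof}

\begin{prop}\label{braid}
The $\Delta_s$ and $\nabla_s$ extend to invertible objects $\Delta_w,\nabla_w\in\CH$ for $w\in W$, with the following properties up to isomorphism.
\begin{itemize}
\item[(a)] One has $\Delta_w*\nabla_{w^{-1}}=v^{2\ell(w)}\one$ and $\Delta_w*\one_\chi=\one_{w\chi}*\Delta_w$. If $\ell(ww')=\ell(w)+\ell(w')$, then $\Delta_w*\Delta_{w'}=\Delta_{ww'}$ and $\nabla_w*\nabla_{w'}=\nabla_{ww'}$.
\item[(b)] The object $v^{\ell(t_\lambda)}\cO(\lambda)$ equals $\nabla_{t_\lambda}$ if $\lambda$ is dominant, and $\Delta_{t_\lambda}$ if $\lambda$ is antidominant.
\item[(c)] For every $s\in S$ there is an object $C_s$ satisfying {\rm(\ref{triangles})}.
\end{itemize}
\end{prop}
\begin{proof}
Choose a central isogeny onto $\hG$ from the product of a simply connected group and a torus, with weight lattice $\Lambda'\supset\Lambda$. Letting this group act on the same varieties gives a monoidal category $\CH'$ graded by $\Lambda'/\Lambda$. Its neutral part is $\CH$, and Lemma \ref{rankone} holds in $\CH'$ for $\lambda\in\Lambda'$.

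The braid group of $\Lambda'\rtimes W_0$ has generators $\sigma_w$, with $\sigma_w\sigma_{w'}=\sigma_{ww'}$ when the lengths add. We use its Bernstein presentation \cite[\S1.1]{BR}. The generators are the $\sigma_s$ for $s\in S_0$ and elements $\theta_\lambda$ for $\lambda\in\Lambda'$, where $\theta_\lambda=\sigma_{t_\lambda}$ for dominant $\lambda$. The relations are the braid relations of $W_0$, the rule $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$, and
$$\sigma_s\theta_\lambda=\theta_\lambda\sigma_s\ \text{ if }\langle\lambda,\alpha_s^\vee\rangle=0,\qquad\sigma_s\theta_{s\lambda}\sigma_s=\theta_\lambda\ \text{ if }\langle\lambda,\alpha_s^\vee\rangle=1.$$
By Lemma \ref{rankone} and Proposition \ref{exceptional}, the rules $\sigma_s\mapsto v^{-1}\nabla_s$ and $\theta_\lambda\mapsto\cO(\lambda)$ define a homomorphism to the group of isomorphism classes of invertible objects of $\CH'$. Let $v^{-\ell(w)}\nabla_w$ be the image of $\sigma_w$, and define $\Delta_w$ by the first formula in (a). Their degree is the class of $w$ in $\Lambda'/\Lambda$, so they lie in $\CH$ for $w\in W$. The rule for $\one_\chi$ can be checked on generators. This proves (a) and (b).

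Let $s\in S\setminus S_0$. Then $\sigma_s$ is conjugate to $\sigma_{s'}$ for some $s'\in S_0$. Indeed, in types $E_8$, $F_4$ and $G_2$ the affine node is joined to a finite node by a simple bond. In all other types, an element of length zero moves it to a finite node. Conjugating (\ref{triangles}) for $s'$ gives (c).
\end{proof}

For $w=t_\lambda u\in W$ we put
$$\cE_w=v^{\ell(w)-\ell(u)}\cO(\lambda)*\Delta_u.$$
The members of the exceptional collection are then the $v^n\one_\chi*\cE_w$ with $n\in\bbZ$ and $w\in W$.

\begin{lemma}\label{walk}
Let $w=\omega s_1\cdots s_n$ be a reduced expression, with $\ell(\omega)=0$. Then $\cE_w\simeq\Delta_\omega*\cK_1*\cdots*\cK_n$, where each $\cK_j$ is $\Delta_{s_j}$ or $\nabla_{s_j}$. If $w=t_\lambda u$ has minimal length in $W_0w$, then $\lambda$ is dominant and $\cE_w\simeq\nabla_w$.
\end{lemma}
\begin{proof}
Let $z=t_\mu$ with $\mu$ sufficiently antidominant. Then $\ell(zw)=\ell(t_{\mu+\lambda})+\ell(u)$ by (\ref{length}), so
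$$\cE_w\simeq v^{\ell(z)+\ell(w)-\ell(zw)}\Delta_z^{-1}*\Delta_{zw}.$$
This telescopes into $\Delta_\omega$ times factors $v^{\ell(y)+1-\ell(ys_j)}\Delta_y^{-1}*\Delta_{ys_j}$. Such a factor is $\Delta_{s_j}$ if $ys_j>y$, and $\nabla_{s_j}$ otherwise. If $w$ is minimal in $W_0w$, it maps the fundamental alcove into the dominant chamber, so all $m_\beta(w)\geq0$. Then $\lambda$ is dominant and $\ell(zw)=\ell(z)-\ell(w)$. Hence every factor is $\nabla_{s_j}$.
\end{proof}

\subsection{Effective sheaves}

For a fixed point $(\chi,x)$ of $\tY$ put
$$d(\chi,x)=\#\big((xR^+\cap R^+)\setminus R_\chi\big).$$
This is the number of positive weights of $2\rho$ on the normal space at $x$ to the fixed locus of $\chi(\Gamma)$ in $\cB$. For $\cM\in\CM$ we define
$$\ord_{\chi,x}(\cM)=\nu_x(\cM|_{X_\chi})-d(\chi,x),\qquad \ord(\cM)=\min_{\chi,x}\ord_{\chi,x}(\cM).$$
We call $\cM$ \emph{effective} if $\ord(\cM)\geq0$. On the component $\chi=1$ we have $d=0$, and the condition says that all weights of the fibre at the base point are characters of $V_{\hT}$. The effective objects form a triangulated subcategory $\CM^+$. Put
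$$\CH^+=\{\cK\in\CH:\ \cK*\CM^+\subset\CM^+\}.$$
This is a monoidal triangulated subcategory of $\CH$, and $v\CH^+$ is a two-sided ideal in it. So the Verdier quotient $\CH_0=\CH^+/v\CH^+$ is monoidal and acts on $\CM_0=\CM^+/v\CM^+$. One has $K_0(\CH_0)=K_0(\CH^+)/v$ and $K_0(\CM_0)=K_0(\CM^+)/v$.

To determine $\CH^+$ we introduce two integers. For $x,u\in W_0$ and $w=t_\lambda u$ let
\begin{align*}
a(x,u)&=\ell(x)+\ell(u)-\ell(xu)=\sum_{\beta\in R(u)}(1-\sgn(x\beta)),\\
b(x,w)&=\ell(w)-\ell(u)+\langle x\lambda,2\rho\rangle+a(x,u)\\
&=\ell(w)+\sum_{\beta\in R^+}\sgn(x\beta)\,m_\beta(w).
\end{align*}
By (\ref{length}) we have $b(x,w)\geq0$. Equality holds when $xw$ maps the fundamental alcove into the antidominant chamber. Thus
\begin{equation}\label{minb}
\min_{x\in W_0}b(x,w)=0.
\end{equation}

\begin{lemma}\label{lower}
For $\cM\in\CM$ one has $\ord_{\chi,x}(\cE_w*\cM)\geq b(x,w)+\ord(\cM)$. In particular $\cE_w\in\CH^+$.
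\end{lemma}
\begin{proof}
We must show that $\ord_{\chi,x}(\Delta_u*\cM)\geq a(x,u)+\ord(\cM)$. We use induction on $\ell(u)$. Write $u=su'$ with $u'<u$, and put $\cM'=\Delta_{u'}*\cM$ and $\beta=x\alpha_s$. The difference $d(\chi,x)-d(\chi,xs)$ is $\sgn(\beta)$ if $\beta\notin R_\chi$, and zero otherwise. By Lemma \ref{weights} with $f=\nu$, the number $\ord_{\chi,x}(\Delta_s*\cM')$ is in every case at least the smaller of
$$\ord_{\chi,xs}(\cM')+1-\sgn(\beta)\qquad{\rm and}\qquad\ord_{\chi,x}(\cM')+\max(0,-\langle\beta,2\rho\rangle).$$
For the first term, note that $a(xs,u')+1-\sgn(\beta)=a(x,u)$.

For the second, put $y=xu'$. Then
$$a(x,u')-a(x,u)=\ell(s_\beta y)-\ell(y)-1,$$
and $y^{-1}\beta=u'^{-1}\alpha_s$ is positive. If $\beta>0$, this difference is therefore non-negative. If $\beta<0$, it is at least $-\ell(s_\beta)-1$. It remains to recall that $\ell(s_\gamma)+1\leq\langle\gamma,2\rho\rangle$ for $\gamma\in R^+$. This is an equality for simple $\gamma$. For any other $\gamma$, some simple reflection lowers the right side by at least two and changes the left side by at most two.
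\end{proof}

The next lemma shows that this bound is attained, and that distinct members of the collection cannot cancel each other.

\begin{lemma}\label{sharp}
Let $\cK_j=v^{n_j}\one_{\psi_j}*\cE_{w_j}$ be a non-empty finite family of distinct members, and let $b=\min_jn_j$. There are an index $j_0$, an object $\cL\in\CM^+$, a fixed point $(\chi,x)$ and a character $\eta$ with $\nu(\eta)-d(\chi,x)=b$, such that:
\begin{itemize}
\item[(i)] the coefficient of $\eta$ in $[(\cK_{j_0}*\cL)_{\chi,x}]$ is $1$;
\item[(ii)] $\eta$ is not a weight of $(\cK_j*\cL)_{\chi,x}$ for $j\neq j_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $w_j=t_{\lambda_j}u_j$. By (\ref{minb}) we can choose $\psi$ and $x$ such that the set
$$J=\{j:\ \psi_j=\psi,\ n_j+b(x,w_j)=b\}$$
is not empty. Let $u$ be maximal among the $u_j$ with $j\in J$. Among the $j\in J$ with $u_j=u$, let $j_0$ minimize $h(x\lambda_j)$. It is unique, because $h$ is injective and $n_j=b$ on $J$. Put $\lambda=\lambda_{j_0}$, $w=w_{j_0}$ and $\chi=x\psi$.

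Let $\cL$ be the line bundle $v^m\cO(\mu)$ on the component $\tY_{u^{-1}\psi}$. Here $xu\mu$ is antidominant and far from all walls, and $m$ is fixed by the condition $\ord_{\chi,xu}(\cL)=0$. The weights of $\cL$ at the other fixed points of this component are the $v^me^{y\mu}$ with $y\neq xu$. On them $\nu$ is much larger, so $\ord(\cL)=0$.

Iterating Lemma \ref{weights} gives
$$[(\Delta_u*\cL)_{\chi,x}]=\sum_{y\leq u}c_y\,v^me^{xy\mu},$$
with rational functions $c_y$ which do not depend on $\mu$. The function $c_u$ is a product over $\beta\in xR(u)$. The factor is $v$ if $\beta\notin R_\chi$, and it is $(1-v^2e^\beta)/(1-e^\beta)$ otherwise. Expand all $c_y$ as series in increasing values of $h$. The lowest term of $c_u$ is $v^r$, where each $\beta\in xR(u)$ contributes $1$ to $r$ if $\beta\notin R_\chi$, and $1-\sgn(\beta)$ otherwise. Since $xu\mu$ is far from the walls, the lowest term of $[(\cK_{j_0}*\cL)_{\chi,x}]$ is the monomial
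$$\eta=v^{b+\ell(w)-\ell(u)+r+m}\,e^{x\lambda+xu\mu}.$$
This proves (i). We have
$$d(\chi,xu)-d(\chi,x)=-\sum_{\beta\in xR(u)\setminus R_\chi}\sgn(\beta)=a(x,u)-r.$$
Together with $\nu(v^me^{xu\mu})=d(\chi,xu)$, this gives $\nu(\eta)-d(\chi,x)=b+b(x,w)=b$.

Suppose that $\eta$ is a weight of $(\cK_j*\cL)_{\chi,x}$. Then $\psi_j=\psi$, and $j\in J$ by Lemma \ref{lower}. Lemma \ref{weights} with $f=h$ gives
$$h(x\lambda)+h(xu\mu)\geq h(x\lambda_j)+\min_{y\leq u_j}h(xy\mu).$$
For $y\neq u$ the difference $h(xy\mu)-h(xu\mu)$ is as large as we like. So $u\leq u_j$, and $u_j=u$ by maximality. The inequality now reads $h(x\lambda)\geq h(x\lambda_j)$, whence $j=j_0$.
\end{proof}

\begin{prop}\label{generation}
The objects $v^n\one_\chi*\cE_w$ with $n\geq0$, $\chi\in\bbT^\vee$ and $w\in W$ form a full exceptional collection in $\CH^+$. All $\Delta_w$, $\nabla_w$ and $C_s$ lie in $\CH^+$.
\end{prop}
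\begin{proof}
These members lie in $\CH^+$ by Lemma \ref{lower}. Conversely, let $0\neq\cK\in\CH^+$, and apply Lemma \ref{sharp} to its constituents $\cK_j$. Only $\cK_{j_0}\otimes V_{j_0}$ contributes to the $\eta$-weight space of $(\cK*\cL)_{\chi,x}$, and its contribution is not zero. So $b\geq\ord(\cK*\cL)\geq0$. This proves the first assertion.

By Lemma \ref{walk}, we have $\Delta_\omega=\nabla_\omega=\cE_\omega$ if $\ell(\omega)=0$, and one of $\Delta_s,\nabla_s$ equals $\cE_s$ if $s\in S$. The second assertion now follows from (\ref{triangles}) and Proposition \ref{braid}(a).
\end{proof}

\subsection{Pro-$p$ Iwahori--Hecke algebras}

Let $\bH$ be the $\bbZ[v]$-algebra generated by elements $T_w$ for $w\in W$, with $T_1=1$, and by orthogonal idempotents $1_\chi$ for $\chi\in\bbT^\vee$, with sum $1$. The relations are
$$\begin{array}{rcll}
T_w1_\chi&=&1_{w\chi}T_w,&\\[2pt]
T_wT_{w'}&=&T_{ww'}&\text{if }\ell(ww')=\ell(w)+\ell(w'),\\[2pt]
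T_s^2&=&v^2+(v^2-1)e_sT_s&\text{for }s\in S,
\end{array}$$
where now $e_s=\sum_{\chi:\,\alpha_s\in R_\chi}1_\chi$. The elements $1_\chi T_w$ span $\bH$. The direct factor belonging to $\chi=1$ is the affine Hecke algebra over $\bbZ[v]$ with parameter $v^2$. We call $\bH$ the \emph{generic pro-$p$ Iwahori--Hecke algebra}, because of the following lemma.

\begin{lemma}\label{specialize}
The algebra $(\bH/v\bH)\otimes k$ is isomorphic to $\sH^{(1)}_k$.
\end{lemma}
\begin{proof}
Let $W^{(1)}$ be the quotient of $N_G(T)(F)$ by the maximal pro-$p$ subgroup of $T(F)$. It is an extension of $W$ by $\bbT$. By \cite[Thm.~2.2]{V3}, the algebra $\sH^{(1)}_k$ has a basis $(\tau_n)_{n\in W^{(1)}}$ with $\tau_n\tau_{n'}=\tau_{nn'}$ when the lengths add, and
$$\tau_{n_s}^2=q\,\tau_{n_s^2}+\tau_{n_s}\sum_{a\in\Gamma}\tau_{\alpha_s(a)}\qquad(s\in S).$$
Here $n_s$ is a lift of $s$ coming from the corresponding ${\rm SL}_2$, so that $n_s^2=\alpha_s(-1)$. For $s\in S_0$ we take the lifts given by a pinning, which satisfy the braid relations. Identify $1_\chi$ with the idempotent of $\chi$ in $k[\bbT]$. Then the sum over $a$ equals $(q-1)e_s$.

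It remains to remove the signs $\alpha_s(-1)$. For $\beta\in R$, let $\zeta_\beta\in k[\bbT]^\times$ have $\chi$-component $1$ if $\beta(\chi(-1))=1$, and a fixed square root of $-1$ otherwise. Then $\zeta_\beta^2=\beta(-1)$, $\zeta_{-\beta}=\zeta_\beta$ and $u(\zeta_\beta)=\zeta_{u\beta}$. For $s\in S_0$ put $\dot s=n_s\zeta_{\alpha_s}\in k[W^{(1)}]$. These elements have square $1$. They satisfy the braid relations, since both sides of such a relation acquire the product of the $\zeta_\beta$ over the same positive system of rank two. Embed $\Lambda$ in $W^{(1)}$ by means of a uniformizer, with the sign which gives (\ref{length}). We obtain a homomorphism $W\to k[W^{(1)}]^\times$, $w\mapsto\dot w$, where $\dot w$ is a lift of $w$ times a unit of $k[\bbT]$.

We claim that $\dot se_s=n_se_s$ for all $s\in S$. This is clear for $s\in S_0$. Otherwise $s=t_{\alpha_s}us'u^{-1}$ with $s'\in S_0$ and $u\alpha_{s'}=\alpha_s$. The element $n_{s'}e_{s'}$ commutes with $k[\bbT]$. So the units of $k[\bbT]$ in $\dot u$ and $\dot u^{-1}$ cancel, and $\dot se_s=n_s\alpha_s(a)e_s$ for some $a\in\Gamma$. This equals $n_se_s$.

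Extending $\tau$ linearly, we now get $\tau_{\dot s}^2=q+(q-1)e_s\tau_{\dot s}$. So $T_w\mapsto\tau_{\dot w}$ defines a homomorphism. It maps the spanning set $1_\chi T_w$ to a basis.
\end{proof}

The same proof shows that $v\mapsto\sqrt q$ specializes $\bH$ to the complex pro-$p$ Iwahori--Hecke algebra.

\begin{thm}\label{main}
The rules $T_w\mapsto[\Delta_w]$ and $1_\chi\mapsto[\one_\chi]$ define an isomorphism of $\bbZ[v]$-algebras
$$\bH\car K_0(\CH^+).$$
Inverting $v$ gives $\bH[v^{-1}]\simeq K_0(\CH)$. Setting $v=0$ gives an isomorphism of $k$-algebras
$$\sH^{(1)}_k\car K_0(\CH_0)\otimes k.$$
\end{thm}
\begin{proof}
The objects lie in $\CH^+$ by Proposition \ref{generation}. The first two relations of $\bH$ hold by Proposition \ref{braid}(a). By (\ref{triangles}) we have $[\nabla_s]=[\Delta_s]+(1-v^2)[e_s]$ and $[\nabla_s][\Delta_s]=v^2$, which gives the third. So we obtain a homomorphism.

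By Lemma \ref{walk}, the class $[\cE_w]$ is the image of an element $E_w\in\bH$ such that $E_w-T_w$ is a $\bbZ[v]$-linear combination of the $1_\chi T_y$ with $\ell(y)<\ell(w)$. Hence the $1_\chi E_w$ span $\bH$. Their images form a $\bbZ[v]$-basis of $K_0(\CH^+)$ by Proposition \ref{generation}. So the homomorphism is bijective. The other assertions follow from Proposition \ref{exceptional} and Lemma \ref{specialize}.
\end{proof}

By (N), applied to the $\fb_\chi$, the category $\CM^+$ is generated by the effective line bundles on the components $\tY_\chi$. Their classes are independent, as one sees on the fibres. Since $d\geq0$, the $\bH$-module $K_0(\CM^+)$ is therefore a direct sum of monomial ideals of $A$, one for each $\chi$. The summand for $\chi=1$ is $A$ itself, and there $T_s\cdot1=v^2$ for $s\in S_0$. We call $M=K_0(\CM_0)\otimes k$ the \emph{spherical module}.

\begin{cor}\label{spherical}
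The $\sH_k^{(1)}$-module $M$ is faithful, and it is finitely generated over the centre of $\sH^{(1)}_k$. Let ${\mathfrak m}$ be a maximal ideal of the centre. The Jordan--H\"older factors of $M/{\mathfrak m}M$ are exactly the simple $\sH^{(1)}_k$-modules killed by ${\mathfrak m}$. Every simple module arises in this way.
\end{cor}
\begin{proof}
A non-zero element of $\sH_k^{(1)}$ has the form $\sum_jc_j[\one_{\psi_j}*\cE_{w_j}]$ with distinct members and $c_j\in k^\times$. Apply Lemma \ref{sharp}, where now $b=0$. The coefficient of $\eta$ at $(\chi,x)$ vanishes on $v\CM^+$, so it defines a linear form on $M$. On the product of our element with $[\cL]$ it takes the value $c_{j_0}\neq0$. So $M$ is faithful.

The ring $A$ is noetherian, and it acts through the $\bbZ[v]$-span of the $[\cE_{t_\lambda}]$. So $M$ is finitely generated over $\sH^{(1)}_k$. This algebra is finite over its centre, which is a finitely generated $k$-algebra \cite{V1}. Hence $M$ is finite over the centre, and every simple module $L$ is killed by some ${\mathfrak m}$. Faithfulness gives an embedding $\sH^{(1)}_k\hookrightarrow M^{\oplus r}$, so $L$ is a subquotient of $M$. By the Artin--Rees lemma it is a subquotient of some $M/{\mathfrak m}^nM$. Each ${\mathfrak m}^jM/{\mathfrak m}^{j+1}M$ is a quotient of a sum of copies of $M/{\mathfrak m}M$, which finishes the proof.
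\end{proof}

\vskip8pt

Remark: For ${\rm GL}_2$ the spherical module of \cite{PS} is free of rank one over the commutative subalgebra. This cannot be arranged for ${\rm GL}_3$ when $q>2$, which explains the correction term $d$. Indeed, suppose that multiplication on $\bigoplus_\chi A1_\chi$ extends to an action of $\bH$, and let $s\in S_0$ and $\alpha_s\notin R_\chi$. Then $T_s(f1_{s\chi})=g_\chi s(f)1_\chi$ with $g_\chi s(g_{s\chi})=v^2$. So $g_\chi$ is a monomial up to sign. Stability under all $E_{t_\lambda s}$ gives $\nu(xg_\chi)\geq1-\sgn(x\alpha_s)$ for $x\in W_0$, and likewise for $g_{s\chi}$. The product relation forces equality. But no affine function on the hexagon $W_0\rho$ equals $0$ at three vertices and $2$ at the others.

\section{Affine flag varieties}

In this section $G$ is semisimple and simply connected, so that $(W,S)$ is a Coxeter group. We write $\star$ for the Demazure product on $W$, which is the associative product determined by $w\star s=\max(w,ws)$. We work on the components where $\tau=1$, and use a superscript ${\rm un}$ for the corresponding factors of our categories. There $Y=\fg$, the map $\pi$ is the Grothendieck--Springer map, and $e_s=\one$ for all $s$.

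\vskip8pt

Let $\cF$ be the affine flag variety over $k$ of the split group with the root datum of $G$. Let $j_w$ be the inclusion of the Schubert cell of $w$, with closure $S_w$. Let $\Shv(\cF)$ be the abelian category of Iwahori-equivariant constructible \'etale sheaves of $k$-vector spaces supported on finitely many cells. Denote by $k_w$ the constant sheaf on $S_w$.

Stabilizers are connected, so equivariant sheaves are constant on the cells. Since $S_w$ is normal \cite{Fa}, we have $k_w=R^0j_{w*}k$. So $\Hom(-,k_w)$ is the dual of the stalk at $w$, and $k_w$ is injective in $\Shv(\cF)$. Any object $\cV$ embeds into $\bigoplus_wR^0j_{w*}j_w^*\cV$ with a cokernel of smaller support. Therefore $D^b\Shv(\cF)$ is the bounded homotopy category of finite sums of the $k_w$. The space $\Hom(k_w,k_y)$ is spanned by the restriction map if $y\leq w$, and it is zero otherwise.

The non-empty fibres of the projection from $S_w$ to the partial affine flag variety of $s\in S$ are points or projective lines. In characteristic $p$ one has $R\Gamma(\bP^1,k)=k$. By proper base change, the convolution of $k_w$ and $k_s$ is therefore $k_{w\star s}$. It follows that the convolution of $k_w$ and $k_y$ is $k_{w\star y}$, compatibly with restriction maps. Termwise convolution of complexes of injectives makes $D^b\Shv(\cF)$ a monoidal category.

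\begin{lemma}\label{orth}
In $\CH^{\rm un}$, the group $\Hom^\bullet(\Delta_w,v^n\nabla_y)$ vanishes if $w\neq y$ or $n>0$. For $w=y$ and $n=0$ it is $k$, in degree zero.
\end{lemma}
\begin{proof}
Let first $w=1$. Write $y=xy'$, where $x\in W_0$ and $y'=t_\lambda u$ is minimal in $W_0y$. By Lemma \ref{walk}, the group equals $\Hom^\bullet(\Delta_{x^{-1}},v^{n+2\ell(x)}\cE_{y'})$, and $\lambda$ is dominant. Suppose it is not zero. Proposition \ref{exceptional} gives $h(\lambda)\leq0$, so $\lambda=0$ and $y'=1$. The same proposition then gives $x=1$ and $n\leq0$, as well as the value for $n=0$.

Now let $sw<w$ and argue by induction on $\ell(w)$. The group equals $\Hom^\bullet(\Delta_{sw},v^{n-2}\nabla_s*\nabla_y)$. If $sy>y$, then $\nabla_s*\nabla_y=\nabla_{sy}$ and $w\neq y$, so the group vanishes. If $sy<y$, then $sw\neq y$, so $\Delta_{sw}$ has no morphisms to twists of $\nabla_y$. By (\ref{triangles}) we may replace $\nabla_s$ by $\Delta_s$. We obtain $\Hom^\bullet(\Delta_{sw},v^n\nabla_{sy})$.
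\end{proof}

\begin{lemma}\label{tilting}
The $\nabla_w$ generate $\CH_0^{\rm un}$. In this category, $\Hom^\bullet(\nabla_w,\nabla_y)$ is $k$, in degree zero, if $y\leq w$, and it is zero otherwise.
\end{lemma}
\begin{proof}
Consider the subcategory generated by the $v^n\nabla_y$ with $n\geq0$. For each $s$ and $y$ it contains one of $\nabla_s*\nabla_y$ and $\Delta_s*\nabla_y$, hence both by (\ref{triangles}). By Lemma \ref{walk} and Proposition \ref{generation} it equals $\CH^{+,\rm un}$. So Lemma \ref{orth} shows that $\Delta_w$ is left orthogonal to $v\CH^{+,\rm un}$. Morphisms out of $\Delta_w$ are therefore unchanged in the quotient, and
\begin{equation}\label{dual}
\Hom^\bullet_{\CH_0}(\Delta_w,\nabla_y)=\begin{cases}k&\text{if }w=y,\\0&\text{otherwise.}\end{cases}
\end{equation}

In $\CH_0^{\rm un}$ we have $C_s\simeq\nabla_s$, and (\ref{triangles}) becomes
\begin{equation}\label{modv}
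\Delta_s\longrightarrow\nabla_s\stackrel{\varepsilon_s}{\longrightarrow}\one,\qquad\Delta_s*\nabla_s=0=\nabla_s*\Delta_s.
\end{equation}
So $\Delta_y*\nabla_s$ is zero if $ys<y$, and it is an extension of $\Delta_y$ by $\Delta_{ys}$ if $ys>y$. For $ws>w$, the interval $\{z\leq ws\}$ is the disjoint union of the pairs $\{y,ys\}$ with $y\leq w$ and $ys>y$. By induction, $\nabla_w$ is a successive extension of the $\Delta_y$ with $y\leq w$, each occurring once and without shift. Now apply (\ref{dual}).
\end{proof}

\begin{thm}\label{duality}
There is an equivalence of monoidal triangulated categories
$$\CH_0^{\rm un}\car D^b\Shv(\cF)$$
which sends $\nabla_w$ to the constant sheaf on $S_w$, for every $w\in W$.
\end{thm}
\begin{proof}
By (\ref{modv}) we have $\nabla_s*\nabla_s\simeq\nabla_s$, and hence $\nabla_w*\nabla_y\simeq\nabla_{w\star y}$. We have to choose these isomorphisms, and the morphisms of Lemma \ref{tilting}, compatibly.

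First, $\Hom^\bullet(\cK*\Delta_s,\one)=0$ for all $\cK\in\CH_0^{\rm un}$. It suffices to check this for $\cK=\Delta_y$. If $ys>y$, then $\Delta_y*\Delta_s=\Delta_{ys}$. If $ys<y$, then $\Delta_y*\Delta_s\simeq\Delta_y[-1]$ by (\ref{modv}). In both cases (\ref{dual}) gives the vanishing. So composition with ${\rm id}*\varepsilon_s$ is a bijection $\Hom(\cK,\one)\to\Hom(\cK*\nabla_s,\one)$. It follows that for any word, reduced or not,
\begin{equation}\label{counit}
\varepsilon_{s_1}*\cdots*\varepsilon_{s_n}:\ \nabla_{s_1}*\cdots*\nabla_{s_n}\longrightarrow\one\quad\text{is not zero.}
\end{equation}

Choose a non-zero morphism $\varepsilon_w:\nabla_w\to\one$ for each $w$, with $\varepsilon_1={\rm id}$. Let $y\leq w$. A reduced word for $y$ is a subword of one for $w$. Applying $\varepsilon_s$ to the omitted letters gives a morphism $\nabla_w\to\nabla_y$, whose composite with $\varepsilon_y$ is not zero by (\ref{counit}). So there is a unique $r_{w,y}:\nabla_w\to\nabla_y$ with $\varepsilon_y\circ r_{w,y}=\varepsilon_w$. Again by (\ref{counit}), there is a unique isomorphism $\nabla_w*\nabla_y\simeq\nabla_{w\star y}$ which matches $\varepsilon_w*\varepsilon_y$ with $\varepsilon_{w\star y}$.

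All these morphisms commute with the maps to $\one$, and so do their convolutions and the associativity and unit constraints. Any diagram formed from them commutes, because the spaces of morphisms have dimension at most one and the maps to $\one$ are not zero. So $k_w\mapsto\nabla_w$, with restriction maps going to the $r_{w,y}$, is a monoidal equivalence between the additive categories generated by these objects.

By Lemma \ref{tilting} there are no morphisms of non-zero degree between the $\nabla_w$. Since $\CH_0^{\rm un}$ is enhanced, this equivalence therefore extends to a fully faithful exact monoidal functor from the bounded homotopy category, which is $D^b\Shv(\cF)$, to $\CH_0^{\rm un}$. It is essentially surjective because the $\nabla_w$ generate.
\end{proof}

We turn to the affine Grassmannian $\cG$ over $k$. Let $\Shv(\cG)$ be the category of constructible \'etale $k$-sheaves on $\cG$ which are equivariant for the positive loop group. For dominant $\lambda$, let $\cG_{\leq\lambda}$ be the closure of the orbit of $\lambda$. Its preimage in $\cF$ is $S_{w_0\star t_\lambda\star w_0}$, where $w_0$ is the longest element of $W_0$. Our description of the injectives applies to $\cG$ as well. It shows that pull-back identifies $D^b\Shv(\cG)$ with the subcategory of $D^b\Shv(\cF)$ generated by the $k_{w_0\star t_\lambda\star w_0}$. This subcategory is stable under convolution.

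On the dual side, let $\CS^+\subset D^b\Coh^{\tG}(\fg)$ consist of the objects whose fibre at $0$ has only characters of $V_{\hT}$ as weights. It is stable under tensor products. Put $\CS_0=\CS^+/v\CS^+$. Let $L(\lambda)$ be the simple $\hG$-module of highest weight $\lambda$. By (N), the objects $\cL_\lambda=v^{\ell(t_\lambda)}L(\lambda)\otimes\cO_\fg$ generate $\CS_0$.

\begin{cor}\label{satake}
There is an equivalence $\CS_0\simeq D^b\Shv(\cG)$. It takes tensor products to convolutions, and it takes $\cL_\lambda$ to the constant sheaf on $\cG_{\leq\lambda}$.
\end{cor}
\begin{proof}
Let $\cM\in\CM^{+,\rm un}$. By the Koszul complex, the fibre of $\pi_*\cM$ at $0$ is a successive extension of the $v^{2j}R\Gamma(\cB,\cM\otimes\Omega^j)$. For the Bruhat cells of $\cB$, the weights of $\Omega^j_x\otimes\det N_x$, of $N_x$ and of the cotangent space of the cell are sums of positive roots. So Lemma \ref{local} gives $\nu\geq2j$ on the weights of the $j$-th term. These weights are permuted by $W_0$. Hence $\pi_*\cM\in\CS^+$.

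For $\cM=v^{\ell(t_\lambda)}\cO(\lambda)$ with $\lambda$ dominant, the term $j=0$ is the module $v^{\ell(t_\lambda)}H^0(\cB,\cO(\lambda))$, by Kempf's theorem. Apart from its socle $v^{\ell(t_\lambda)}L(\lambda)$, its composition factors have smaller highest weights. So the cone of $\cL_\lambda\to\pi_*\cM$ lies in $v\CS^+$. In particular, $\cO\to\pi_*\cO$ is an isomorphism in $\CS_0$.

Let $g:\St\to\fg$ be the projection. We have $g_*\cK=\pi_*(\cK*\cO_{\tY})$ and $g^*\cV*\cM=\pi^*(\cV\otimes\pi_*\cM)$. So $g^*$ and $g_*$ preserve effectivity, and they induce adjoint functors between $\CS_0$ and $\CH_0^{\rm un}$. Base change gives
\begin{gather*}
g_*g^*\cV=\cV\otimes\pi_*\cO\otimes\pi_*\cO,\qquad g^*\cV*g^*\cV'=g^*(\cV\otimes\pi_*\cO\otimes\cV'),\\
g^*g_*\cK=\cO_\St*\cK*\cO_\St.
\end{gather*}
Hence $g^*:\CS_0\to\CH_0^{\rm un}$ is fully faithful and takes tensor products to convolutions. Since $\cL_\lambda\simeq g_*\nabla_{t_\lambda}$ in $\CS_0$, it takes $\cL_\lambda$ to $\cO_\St*\nabla_{t_\lambda}*\cO_\St$. By Theorem \ref{duality} it remains to show that $\cO_\St\simeq\nabla_{w_0}$ in $\CH_0^{\rm un}$.

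The Koszul resolution shows that $\cO_\St$ is balanced. Applying Lemma \ref{hombound} to its first and last constituents, we see that all its constituents have the form $v^n\Delta_u$ with $u\in W_0$. Here $n\geq0$, because $\cO_\St=g^*\cO$ lies in $\CH^+$. By (\ref{push}) we have $\nabla_{w_0}*\cO_\St\simeq\cO_\St$, and by (\ref{modv}) we have $\nabla_{w_0}*\Delta_u=0$ for $u\neq1$. So $\cO_\St\simeq\nabla_{w_0}\otimes V$ in $\CH_0^{\rm un}$, for a graded vector space $V$. Both $\cO_\St$ and $\nabla_{w_0}$ fix the object $\cO_{\tY}$ of $\CM_0$. The weight zero part of the fibre at the base point is an exact functor on $\CM_0^{\rm un}$, and applying it gives $V=k$.
\end{proof}

\vskip8pt

Remark: Assume that $G$ is also simple. By \cite[\S\S3.1--3.2]{S1}, the classes $[\cO_{S_w}]$ form a basis of the $K'$-theory ${\mathbb K}'(\cF)$ with coefficients in $k$, and the Demazure operator $D_s$ sends $[\cO_{S_w}]$ to $[\cO_{S_{w\star s}}]$. So Theorem \ref{duality}, followed by $[k_w]\mapsto[\cO_{S_w}]$, gives an isomorphism
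$$K_0(\CH_0^{\rm un})\otimes k\car{\mathbb K}'(\cF).$$
It carries right convolution with $C_s$ to $D_s$. For $s\in S_0$ the former is the operator $\pi_s^*\pi_{s*}$ of the dual group. The resulting identification of ${\mathbb K}'(\cF)$ with $\sH_k$ sends $[\cO_{S_w}]$ to $\sum_{y\leq w}T_y$. It differs from the one in \cite{S1} by the involution $T_s\mapsto-1-T_s$ of $\sH_k$.

\end{document}
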